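\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand\norm[1]{\lVert#1\rVert}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{qu}{Question}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\title{A local--global principle for recurrence along algebraic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every connected linear algebraic group $G$ over $\Q$, we determine when difference sets of dense subsets of $\Z^d$ meet all $G(\Q)$-orbits through a sublattice depending only on the density. The only obstructions are real and $p$-adic. When there is an obstruction, the local data also determine the extremal density and the chromatic number. In particular, the unit distance graphs of $\Q^d$ and $\R^d$ have the same chromatic number for all $d\geq5$. These results rest on a classification of the $G(\Q)$-invariant measures on the dual of $\Q^d$, with no hypothesis on entropy or unipotents.
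\end{abstract}
\maketitle

\section{\textbf{Introduction}}
Furstenberg, Katznelson and Weiss \cite{FKW} proved that a measurable planar set of positive upper density realises every sufficiently large distance. Magyar found the lattice counterpart. We write $d^*$ for upper Banach density.

\begin{thm}[Lattice distances \cite{Mag}]\label{magyar}
For $d\geq5$ and $\delta>0$ there is a positive integer $k$ such that, whenever $E\subset\Z^d$ has $d^*(E)\geq\delta$, every sufficiently large multiple of $k$ is a squared distance in $E$.
\end{thm}

Much later work replaces the squared distance by other polynomials. Call an integer polynomial $F$ \emph{quantitatively recurrent} if for every $\delta>0$ there is a positive integer $k$ such that
\[F(k\Z^d)\subset F(E-E)\quad\text{whenever }d^*(E)\geq\delta.\]
Bulinski and Fish \cite{BuF}, strengthening results such as those of \cite{BjBu}, proved this for the invariants of certain groups generated by unipotents. They also proved it for $x+P(y)$ with $P(0)=0$ and $\deg P\geq2$. Fish and Skinner \cite{FS} extended the latter result to several variables and obtained an analogue for volumes of simplices; see also \cite{CS}. The form $xy$ was settled only recently.

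\begin{thm}[Quantitative products \cite{GL}]\label{products}
The form $xy$ is quantitatively recurrent.
\end{thm}

In these examples one can move within a level set along a polynomial curve or a torus which is split over $\Q$. Many forms have a large symmetry group but allow neither motion. This suggests two questions about a connected linear algebraic group $G$ over $\Q$ acting linearly on $\Q^d$.

\begin{qu}\label{q1}
When must $E-E$ meet the $G(\Q)$-orbit of every point of $k\Z^d$, for some $k$ depending only on $d^*(E)$?
\end{qu}
\begin{qu}\label{q2}
When an orbit can be avoided, how dense can an avoiding set be, and how many such sets are needed to cover the space?
\end{qu}

We answer both questions for every $G$. Throughout, $\Gamma=G(\Q)$, and a place $p$ is a prime or $\infty$, with $\Q_\infty=\R$. For a subset $S$ of an abelian group $M$, call $I\subset M$ \emph{$S$-free} if $(I-I)\cap S=\emptyset$. Let $\chi(M,S)$ be the least finite number of $S$-free sets covering $M$, or $\infty$ if there is none, and put
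\[\alpha(M,S)=\inf_{\substack{Z\subset M\\ 0<|Z|<\infty}}\ \max\left\{\frac{|I|}{|Z|}: I\subset Z\text{ is $S$-free}\right\}.\]

\begin{exam}[A local obstruction]\label{local}
Let $S\subset\Q^d$. Suppose that a $\Q$-linear map $\lambda$ from the span of $S$ to $\Q_p^n$ sends $S$ into a compact set not containing $0$. Tile $\Q_p^n$ by translates of a small box. Each tile is $\lambda(S)$-free and is joined by $\lambda(S)$ to boundedly many others. Colouring the tiles greedily and pulling back to each coset of the span gives $r:=\chi(\Q^d,S)<\infty$. Hence for \emph{every} $k$ there is a $kS$-free set $E\subset\Z^d$ with $d^*(E)\geq1/r$.
\end{exam}

Our answer to Question \ref{q1} is that nothing else can go wrong.

\begin{thmAlph}[Local--global principle for recurrence]\label{A}
For a connected algebraic $\Q$-subgroup $G\subset\GL_d$ the following are equivalent.
\begin{enumerate}[(i)]
\item For every $\delta>0$ there is a positive integer $k$ such that $(E-E)\cap\Gamma v\neq\emptyset$ for all $v\in k\Z^d$ and all $E\subset\Z^d$ with $d^*(E)\geq\delta$.
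\item For every $v\in\Q^d$ and every place $p$, each linear form on $\Q_p^d$ which is bounded on $G(\Q_p)v$ vanishes there.
\end{enumerate}
\end{thmAlph}

\begin{thmAlph}[A Hasse principle for forms]\label{B}
Let $d\geq2$, and let $F$ be a non-degenerate integer quadratic form in $d$ variables or the norm form of a number field of degree $d$ in an integral basis. Then $F$ is quantitatively recurrent if and only if it has a non-trivial zero over every completion of $\Q$.
\end{thmAlph}

The quadratic case can also be obtained from Theorem \ref{products} and the Hasse--Minkowski theorem. Norm forms behave differently. The norm form of $\Q(\sqrt{13},\sqrt{17})$ has zeros over all completions, so it is quantitatively recurrent. Yet it has no non-trivial rational zero, and its symmetry group contains no non-trivial unipotent subgroup or $\Q$-split torus.

To answer Question \ref{q2} we collect all the local obstructions into one group. Let $V$ be a finite-dimensional representation of $G$ over $\Q$, with dual $W$. Write $W_p=W\otimes\Q_p$ and $W_\A=W\otimes\A$, where $\A$ is the ring of adeles, and set
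\[W_p^b=\{w\in W_p: G(\Q_p)w\text{ is bounded}\},\qquad B(V)=W_\A\cap\prod_pW_p^b.\]
Let $V^b$ be the Pontryagin dual of the closed subgroup $B(V)\subset W_\A$. It is the restricted product of the largest quotients $V_p^b$ of $V\otimes\Q_p$ on which $G(\Q_p)$ acts boundedly. Let $\iota:V\to V^b$ be the natural map.

\begin{thmAlph}[Local--global principle for densities and colourings]\label{C}
Suppose that $\Gamma v$ spans $V$, and let $O$ be the closure of $\iota(\Gamma v)$ in $V^b$. Then
\[\chi(V,\Gamma v)=\chi(V^b,O)\quad\text{and}\quad\alpha(V,\Gamma v)=\alpha(V^b,O).\]
\end{thmAlph}

For rotation groups this identifies discrete distance problems with continuous ones. For a field $K\subset\R$, write $\chi(K^d)$ and $\alpha(K^d)$ for the quantities attached to the set of unit vectors. Let $m_1(\R^d)$ be the supremum of the upper densities of measurable subsets of $\R^d$ with no two points at distance $1$.

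\begin{thmAlph}[Rational and real distances]\label{D}
Let $K=\Q$ if $d\geq5$, let $K=\Q(\sqrt2)$ if $d\in\{3,4\}$, and let $K=\Q(\sqrt2,\sqrt3,\sqrt5,\ldots)$ if $d=2$. Then
\[\chi(K^d)=\chi(\R^d)\quad\text{and}\quad\alpha(K^d)=m_1(\R^d).\]
Moreover, in every finite colouring of $K^d$, all sufficiently large rational numbers are distances between points of the same colour.
\end{thmAlph}

The threshold $d\geq5$ for $\Q^d$ is that of Theorem \ref{magyar}, and here it is sharp: $\chi(\Q^2)=\chi(\Q^3)=2$ and $\chi(\Q^4)=4$ (see \cite{BP}), while $\chi(\R^d)>d$. The second equality says that the Larman--Rogers method \cite{LR} of bounding $m_1(\R^d)$ by finite graphs loses nothing, even with rational vertices when $d\geq5$. The last assertion applies to arbitrary colourings of the plane. It extends the theorems on odd, prime and polynomial distances in \cite{Dav,DMP}, and covers the distances $2^n$ and $n!$ asked about by Soifer and Kahle (see \cite{Kov}).

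All of this follows from two dynamical theorems. Identify $X=\widehat V$ with $W_\A/W$, let $\pi:W_\A\to X$ be the quotient map, and write $\widehat\sigma(v)=\int x(v)\,d\sigma(x)$.

\begin{thmAlph}[Measure rigidity]\label{E}
Let $\sigma$ be an ergodic $\Gamma$-invariant probability measure on $X$. There is a $G$-invariant subspace $V_0\subset V$ such that $\widehat\sigma$ vanishes outside $V_0$, and the projection of $\sigma$ to $\widehat{V_0}$ is the image of a probability measure $\rho$ on $B(V_0)$. Here $\rho$ is the invariant measure on a single orbit of the compact closure of $\Gamma$ in $\prod_p\GL((V_0^*)_p^b)$.
\end{thmAlph}

\begin{thmAlph}[Existence of invariant measures]\label{F}
Every non-empty compact convex $\Gamma$-invariant set of probability measures on $X$ contains a $\Gamma$-invariant measure.
\end{thmAlph}

Theorem \ref{E} was known for $\Q^\times$ acting on $\Q$ \cite{Lin} and, by Bekka and Francini \cite{BeFr}, for groups generated by unipotent one-parameter subgroups over $\Q$. A classification for the symmetry group of $xy$, due to Bj\"orklund and Fish, is used in \cite{GL}. The main new case is that of an arbitrary torus. There we adapt an idea of Einsiedler and Fish \cite{EF}: polynomially many symmetries together with zero entropy force a typical point to be rational. Positive entropy is handled by a theorem of Einsiedler and Lindenstrauss \cite{EL}. Theorem \ref{F} is needed because $\Gamma$ need not be amenable, and it uses Ratner's theorem in the manner of Mozes \cite{Moz}.

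As we understand it, the recent preprint \cite{OAI} passes from arbitrary to measurable colourings of the plane through a rigidity theorem for all algebraic rotations. We do not claim that idea, and the consequences of Theorem \ref{D} for $\R^2$ itself may also follow from that work. We use nothing from it. Finally, our proof gives no explicit bound for $k$ in Theorem \ref{A}.

\section{\textbf{Deduction of combinatorial theorems}}
The spectral measure of a set $A$ in a measure preserving action $T$ of $V$ on $(\Omega,\mu)$ is the measure on $X$ with Fourier transform $w\mapsto\langle T^w1_A,1_A\rangle$.

\begin{lem}\label{corr}
Let $S\subset V$ be $\Gamma$-invariant. In each of the following cases there are a measure preserving action of $V$ and sets $A_i$ as described, such that the sum $\sigma$ of their spectral measures is $\Gamma$-invariant and $\widehat\sigma=0$ on $S$:
\begin{enumerate}[(a)]
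\item a single set $A_1$ of measure $\alpha(V,S)$;
\item a partition $A_1,\ldots,A_r$, provided that $\chi(V,S)\leq r$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), let $\Omega$ be the compact space of $S$-free subsets of $V$, and let $A_1=\{I:0\in I\}$. Every translation invariant probability measure $\mu$ has $\mu(A_1)\leq\alpha(V,S)$, since the mean of $|I\cap Z|$ is $\mu(A_1)|Z|$. Equality is attained by averaging the translates of largest $S$-free subsets of F\o lner sets and passing to a limit. Consider all $\mu$ which attain it.

For (b), let $\Omega$ be the space of $r$-colourings of $V$ with $S$-free classes, let $A_i$ be the event that $0$ has colour $i$, and consider all translation invariant probability measures $\mu$.

In both cases $\Gamma$ acts on $\Omega$, normalises the translations and preserves each $A_i$. The resulting measures $\sigma$ therefore form a non-empty compact convex $\Gamma$-invariant set. They all have the same mass and satisfy $\widehat\sigma=0$ on $S$. Apply Theorem \ref{F}, unless that mass is zero, in which case there is nothing to prove.
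\end{proof}

\begin{lem}\label{transfer}
Let $\iota:V\to M$ be a homomorphism with dense image in a second countable locally compact abelian group, and regard $\widehat M$ as a subgroup of $X$. Let $\sigma$ be the sum of the spectral measures of sets $A_1,\ldots,A_r$. Suppose that
\begin{equation}\label{vanish}
\int_{\widehat M}x(w)\,d\sigma(x)=0\quad\text{for all }w\in S,
\end{equation}
and put $O=\overline{\iota(S)}$. Then there are functions $h_{i,z}:\Omega\to[0,1]$, continuous in $z\in M$ for the $L^2$ norm, with
\[\int h_{i,z}\,d\mu=\mu(A_i),\qquad h_{i,z}h_{i,z'}=0\text{ a.e. if }z-z'\in O.\]
Furthermore $\alpha(M,O)\geq\mu(A_1)$, and $\chi(M,O)\leq r$ if the $A_i$ form a partition.
\end{lem}
\begin{proof}
Let $\mathcal H$ consist of those $f\in L^2(\mu)$ for which $T^wf\to f$ as $\iota(w)\to0$. This closed subspace contains the constants and is stable under conjugation and absolute values. So the orthogonal projection $P$ onto $\mathcal H$ is a conditional expectation. Also $f\in\mathcal H$ exactly when $w\mapsto\langle T^wf,f\rangle$ comes from a continuous positive definite function on $M$. By Bochner's theorem, $P$ is thus the spectral projection attached to $\widehat M$.

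The map $\iota(w)\mapsto T^wP1_{A_i}$ is well defined and uniformly continuous. Let $z\mapsto h_{i,z}$ be its extension to $M$. The integral in \eqref{vanish} equals $\sum_i\langle h_{i,\iota(w)},h_{i,0}\rangle$, whose terms are non-negative. By invariance and continuity, $\langle h_{i,z},h_{i,z'}\rangle=0$ whenever $z-z'\in O$.

For finite $Z\subset M$ and almost every $\omega$, the sets $\{z\in Z:h_{i,z}(\omega)>0\}$ are therefore $O$-free. The first has mean size at least $\mu(A_1)|Z|$. If the $A_i$ form a partition, then $\sum_ih_{i,z}=1$, so these $r$ sets cover $Z$. Compactness then gives $\chi(M,O)\leq r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C} via Theorems \ref{E} and \ref{F}]
Preimages under $\iota$ of $O$-free sets are $\Gamma v$-free. Pulling back a colouring gives $\chi(V,\Gamma v)\leq\chi(V^b,O)$. Pulling back a translation invariant random $O$-free subset of the countable group $\iota(V)$, constructed as in Lemma \ref{corr}, gives $\alpha(V,\Gamma v)\geq\alpha(V^b,O)$.

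Conversely, let $M=\overline{\iota(V)}$, so that $\widehat M=\pi(B(V))$. Take $\sigma$ from either case of Lemma \ref{corr} with $S=\Gamma v$. The restriction of $\sigma$ to $X\setminus\widehat M$ is invariant. By Theorem \ref{E}, almost all of its ergodic components have $V_0\neq V$. A proper invariant subspace misses $\Gamma v$, so the Fourier transform of this restriction vanishes on $\Gamma v$. This proves \eqref{vanish}. Lemma \ref{transfer}, applied on each coset of $M$ in $V^b$, gives the reverse inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} via Theorem \ref{C}]
Suppose that (ii) fails at $v$ and $p$. We may take $v\in\Z^d$. Let $V$ be the span of $\Gamma v$. A form which is bounded on $G(\Q_p)v$ restricts to an element of $W_p^b$, as one sees by evaluating its translates on a basis taken from $\Gamma v$. Hence $v$ has non-zero image in $V_p^b$, on which $\Gamma$ acts through a bounded group. Example \ref{local} shows that (i) fails.

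Now assume (ii). Let $V$ be the $\Q$-span of $\Gamma$ in the space of $d\times d$ matrices, with $G$ acting by left multiplication. Let $V^j\subset V$ consist of the matrices whose first $j$ columns vanish. The $j$th column embeds $V^{j-1}/V^j$ equivariantly in $\Q^d$. By (ii), an element of $W_p^b$ which vanishes on $V^j$ must vanish on $V^{j-1}$. Starting from $V^d=0$ we obtain $W_p^b=0$ for every $p$. Theorem \ref{C}, applied to the identity matrix, gives $\alpha(V,\Gamma)=\alpha(\{0\},\{0\})=0$.

Choose a finite $Z\subset V$ whose $\Gamma$-free subsets all have fewer than $\delta|Z|$ elements. Choose $k$ so that the matrices in $kZ$ are integral. Let $v\in k\Z^d$ and $d^*(E)\geq\delta$. Averaging over large cubes gives $y\in\Z^d$ such that $y+zv\in E$ for at least $\delta|Z|$ elements $z\in Z$. Two of these differ by some $\gamma\in\Gamma$, and then $\gamma v\in E-E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} via Theorem \ref{A}]
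If $F$ has no non-trivial zero over $\Q_p$, then $\{w\in\Q_p^d:F(w)=F(e_1)\}$ is compact and omits $0$. By Example \ref{local}, $F$ is not quantitatively recurrent.

Otherwise let $G$ be $\SO(F)$ or the norm one torus. It is reductive, so invariant subspaces have invariant complements, and (ii) follows once $W_p^b=0$ for $V=\Q^d$ and all $p$. For an isotropic quadratic form with $d\geq3$, the group $G(\Q_p)$ is unbounded and irreducible, so the invariant subspace $W_p^b$ is zero. For $d=2$ the group is $\{\mathrm{diag}(t,t^{-1})\}$ in a suitable basis, with the same conclusion. For the norm form of $L$, the hypothesis says that $L\otimes\Q_p$ is a product of at least two fields. The norm one group is then unbounded in each factor, so again $W_p^b=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D} via Theorems \ref{E} and \ref{F}]
Lemma \ref{corr} holds for $\SO_d(K)$ acting on $K^d$. For $d\geq3$ this follows by restriction of scalars. For $d=2$ the group is abelian, and the Markov--Kakutani theorem replaces Theorem \ref{F}. Let $\sigma$ be a measure supplied by the lemma, and let $\sigma_0$ be its projection to the dual of $\Q^d$, which has Haar measure $m$. We claim that
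\begin{equation}\label{real}
\sigma_0=c\,m+\pi_*\rho\quad\text{with $\rho$ carried by }\R^d\subset\A^d.
\end{equation}

Let $\Sigma\ni2$ be a finite set of primes. There is a number field $L\subset K$ such that the sum of $d$ squares is isotropic at all places of $L$ above $\Sigma$. For $d\geq3$ take $L=K$: three squares are isotropic over $\Q_p$ for odd $p$ and over $\Q_2(\sqrt2)$, and five squares are isotropic over $\Q_2$. For $d=2$ adjoin $\sqrt{8p-1}$ for each $p\in\Sigma$, noting that $1-8p$ is a square in $\Q_p$.

As in the previous proof, $\SO_d$ has no non-zero bounded vectors at these places. Moreover $L^d$ has no non-trivial proper $\SO_d(L)$-invariant $\Q$-subspace. Indeed, the rotations $(t+i)/(t-i)$ with $t\in L$ generate the field $L(i)$, and we may use them in each coordinate plane. Theorem \ref{E} for $L^d$, followed by projection, now gives
\[\sigma_0=c_\Sigma m+\pi_*\rho_\Sigma,\qquad a_p=0\text{ for all $p\in\Sigma$ and $\rho_\Sigma$-a.e. }a.\]
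The map $\pi$ is injective on $\{a:a_2=0\}$, and the image of this set is $m$-null. So $c_\Sigma$ and $\rho_\Sigma$ do not depend on $\Sigma$, which proves \eqref{real}.

Take $S$ to be the set of unit vectors of $K^d$. By \eqref{real}, condition \eqref{vanish} holds for the inclusion $\Q^d\subset\R^d$ and the rational unit vectors, which are dense in the sphere. Lemma \ref{transfer} gives $\chi(\R^d)\leq\chi(K^d)$, and the reverse inequality is trivial.

Averaging over the translates of a finite set gives $m_1(\R^d)\leq\alpha(K^d)$. Conversely, use case (a) of Lemma \ref{corr}, choose a jointly measurable version of $h_{1,z}(\omega)$, and put $E_\omega=\{z:h_{1,z}(\omega)>0\}$. By Fatou's lemma, the mean upper density of $E_\omega$ is at least $\alpha(K^d)$. By Fubini's theorem, for almost every $\omega$ the set $E_\omega\cap(E_\omega+u)$ is null for almost every unit vector $u$. Continuity of translation in $L^1_{\mathrm{loc}}$ extends this to every unit vector. Hence no two density points of $E_\omega$ are at distance $1$, and $m_1(\R^d)\geq\alpha(K^d)$.

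Finally, suppose that a finite colouring avoids an unbounded set $D$ of positive rational distances. Use case (b) with $S=\{w:|w|\in D\}$. In \eqref{real}, the measure $\rho$ is invariant under $\SO_d(\Q)$, hence radial, and $\rho(\{0\})\geq\sum_i\mu(A_i)^2>0$. Thus $\widehat\rho(te_1)\to\rho(\{0\})>0$ as $t\to\infty$. This contradicts $\widehat\rho(te_1)=0$ for $t\in D$.
\end{proof}

\section{\textbf{The reduction to thin measures}}
For a $\Q$-subspace $U\subset W$ let $X_U=\pi(U_\A)$, and let $m_U$ be its Haar probability measure. The annihilator of $X_U$ is $U^\perp\subset V$. By duality, these countably many groups are exactly the closed connected subgroups of $X$, and $m_U*m_{U'}=m_{U+U'}$.

\begin{defn}
A probability measure $\sigma$ on $X$ is \emph{thin} if $\sigma\perp\sigma*m_U$ for every $U\neq0$.
\end{defn}

If $\sigma=\int\nu_y\,dy$ is thin, then so is almost every $\nu_y$. Indeed, a Borel set separating $\sigma$ from $\sigma*m_U$ also separates $\nu_y$ from $\nu_y*m_U$ for almost every $y$.

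Theorem \ref{E} rests on two dichotomies. Each says that an invariant measure either fails to be thin or is carried by very special points. A \emph{lift} of $x\in X$ is an element of $\pi^{-1}(x)$, and superscripts by groups denote fixed subspaces.

\begin{pro}\label{torus}
Let $T$ be a $\Q$-torus acting on $W$, and let $p$ be a prime which splits completely in the splitting field of $T$. If $\sigma$ is thin and $T(\Q)$-invariant, then almost every $x$ has a lift $a$ with $a_p\in W^T\otimes\Q_p$.
\end{pro}

\begin{pro}\label{unip}
Let $N$ be a nilpotent endomorphism of $W$. If $\sigma$ is thin and invariant under $\exp(tN)$ for all $t\in\Q$, then $Nx=0$ for almost every $x$.
\end{pro}

\section{\textbf{Proof of Theorem \ref{E}}}
We use three standard facts. The group $G$ has a maximal torus defined over $\Q$, and $\Gamma$ is Zariski dense in $G$ \cite[\S18]{Bor}. The closure of $\Gamma$ in $G(\Q_p)$ has finite index \cite[\S7.3]{PR}. Since $G$ is connected, a vector or subspace with finite $\Gamma$-orbit is therefore $G$-invariant. Likewise, a vector of $W_p$ with bounded $\Gamma$-orbit lies in $W_p^b$.

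\begin{proof}[Proof of Theorem \ref{E} via Propositions \ref{torus} and \ref{unip}]
\emph{Step 1: finding $V_0$.} For each subspace $U$, choose a Borel set $Y_U$ such that $\sigma|_{Y_U}$ is the part of $\sigma$ absolutely continuous with respect to $\sigma*m_U$. We claim that
\begin{equation}\label{sum}
Y_U\cap Y_{U'}\subset Y_{U+U'}\quad\text{up to a $\sigma$-null set.}
\end{equation}
Let $\lambda$ be the restriction of $\sigma$ to the left side. Its conditional measures on the cosets of $X_U$ are absolutely continuous, so $\lambda\ll\lambda*m_U$. The same holds for $U'$. Hence $\lambda\ll\lambda*m_{U'}*m_U\leq\sigma*m_{U+U'}$, as claimed.

Choose $U$ of largest dimension with $\sigma(Y_U)>0$; the zero subspace is always a candidate. The sets $Y_{\gamma U}=\gamma Y_U$ have equal measure. By \eqref{sum} and maximality, they are essentially disjoint for distinct subspaces $\gamma U$. So $U$ has finite orbit and is $G$-invariant. Ergodicity gives $\sigma\ll\tau:=\sigma*m_U$. Put $V_0=U^\perp$.

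\emph{Step 2: translation invariance.} The density $f=d\sigma/d\tau$ is $\Gamma$-invariant, so $f=c1_Y$ for some set $Y$, by ergodicity. Decompose $f=\sum_\xi f_\xi$ in $L^2(\tau)$ according to the characters $\xi\in V/V_0$ of $X_U$. The norm $\norm{f_\xi}$ is constant along $\Gamma$-orbits. Thus $f_\xi=0$ unless $\xi$ is fixed, in which case $f_\xi$ is itself $\Gamma$-invariant.

It follows that every translate of $f$ by an element $y\in X_U$ is $\Gamma$-invariant. Therefore
\[\sigma(Y+y)=c\,\tau(Y\cap(Y+y))\in\{0,1\}.\]
This is a continuous function of $y$ on a connected group, so it equals $1$. Hence $\sigma$ is $X_U$-invariant, and $\widehat\sigma$ vanishes outside $V_0$.

The projection of $\sigma$ to $X/X_U=\widehat{V_0}$ is thin, since otherwise lifting would give $\sigma(Y_{U'})>0$ for some $U'\supsetneq U$. We replace $V$ by $V_0$ and assume from now on that $\sigma$ is thin.

\emph{Step 3: lifting to the adeles.} Apply Proposition \ref{unip} to a rational basis of the Lie algebra of the unipotent radical $G_u$. As $X=W\otimes_\Q(\A/\Q)$, this shows that $\sigma$ is carried by $X_{W^{G_u}}$. The group $G/G_u$ is reductive, so $W^{G_u}=W^G\oplus W'$ with $W'$ invariant. By ergodicity, the component of $x$ in $X_{W^G}$ is almost surely constant, and it has a $G$-fixed lift. We may therefore assume that $W=W'$.

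Let $T$ be a maximal torus of $G$ defined over $\Q$, and choose $p$ as in Proposition \ref{torus}. The class of $a_p$ in $W\otimes_\Q(\Q_p/\Q)$ depends only on $x=\pi(a)$. Let $R(x)$ be the smallest subspace $R\subset W$ such that this class lies in $R\otimes_\Q(\Q_p/\Q)$. Then $R(\gamma x)=\gamma R(x)$. There are only countably many subspaces, so $R(x)$ almost surely has finite orbit and is $G$-invariant.

Proposition \ref{torus} gives $R(x)\subset W^T$. Hence all conjugates of $T$ act trivially on $R(x)$. Together with $G_u$ they generate $G$, so $R(x)\subset W^G=0$. Thus almost every $x$ has a lift with $a_p=0$. This lift is unique, and so is equivariant and Borel in $x$. We obtain an ergodic $\Gamma$-invariant probability measure $\rho$ on $W_\A$ with $\pi_*\rho=\sigma$.

\emph{Step 4: boundedness.} Let $\rho_q$ be the marginal of $\rho$ at a place $q$, and let $L$ be the span of its support. Take a basis of $L$ from the support. Choose compact neighbourhoods $D_i\subset L$ of its elements, so small that every selection of one point from each $D_i$ is a basis. Choose a compact set $C$ with $\rho_q(C)>1-\min_i\rho_q(D_i)$.

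For each $\gamma\in\Gamma$, every $\gamma D_i$ meets $C$. So $\gamma$ sends some basis from a fixed compact family of bases into $C$. Hence $\Gamma$ acts boundedly on $L$, and $\rho$ is carried by $B(V)$. Viewed on $\prod_qW_q^b$, the measure $\rho$ is invariant and ergodic under the compact closure of $\Gamma$. It is therefore the invariant measure on one orbit.
\end{proof}

\section{\textbf{The toral dichotomy}}
A \emph{solenoid} is the dual of a subgroup of a finite-dimensional $\Q$-vector space. An algebraic factor of a $\Z^2$-action is \emph{virtually cyclic} if a finite index subgroup acts on it through a cyclic group.

\begin{thm}[Einsiedler--Lindenstrauss {\cite[Theorem 1.1]{EL}}]\label{EL}
Let $\Z^2$ act by automorphisms on a solenoid $X$ with no non-trivial virtually cyclic algebraic factor, and let $\nu$ be an ergodic invariant probability measure. There are a finite index subgroup $\Lambda\subset\Z^2$, a decomposition $\nu=\frac1J\sum_{j=1}^J\nu_j$ into $\Lambda$-invariant probability measures, and closed $\Lambda$-invariant subgroups $H_j\subset X$ with the following properties. The measure $\nu_j$ is invariant under translation by $H_j$, and every element of $\Lambda$ has zero entropy for the image of $\nu_j$ on $X/H_j$.
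\end{thm}

\begin{proof}[Proof of Proposition \ref{torus}]
Write $W=W^T\oplus W'$ with $W'$ invariant. We may assume that $W'\neq0$. Below, $\theta$ ranges over the weights of $T$ on $W'$, all of which are non-trivial.

\emph{Step 1: rational points of $T$.} Let $L$ be the splitting field, so that $T(L)\cong(L^\times)^r$. Let $p'\neq p$ be another completely split prime, and fix embeddings of $L$ in $\Q_p$ and $\Q_{p'}$. The norm map $\mathrm{Nm}:T(L)\to T(\Q)$ becomes surjective after completion at either prime. By weak approximation in $L$, its image is dense in $T(\Q_p)\times T(\Q_{p'})$. So the image contains $g,g'$ such that, for every $\theta$,
\begin{equation}\label{hyp}
|\theta(g)|_p\neq1,\qquad|\theta(g')|_p=1,\qquad|\theta(g')|_{p'}\neq1.
\end{equation}
In particular $\theta(g)$ and $\theta(g')$ are multiplicatively independent.

Write $g=\mathrm{Nm}(y)$ and put $u(t)=\mathrm{Nm}(1+t(y-1))$, with the operations taken coordinatewise in $L^r$. This rational curve in $T$ is defined over $\Q$ and passes through $1$ and $g$. Hence each $\theta\circ u$ is a non-constant rational function. There is thus a constant $D$ such that, for each large integer $t$, the matrix
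\[Q(t,t')=\big(1-u(t')u(t)^{-1}\big)^{-1}\in\GL(W')\]
exists for all but at most $D$ integers $t'$.

\emph{Step 2: zero entropy.} The ergodic components of $\sigma$ under $\langle g,g'\rangle\cong\Z^2$ have the form $\delta_{x_0}\times\nu$ on $X_{W^T}\times X_{W'}$, and almost every $\nu$ is thin. By multiplicative independence, $\Z^2$ acts faithfully on every non-zero invariant subgroup of $V'=\widehat{X_{W'}}$. So Theorem \ref{EL} applies to $\nu$.

Since $\nu$ is thin, each $H_j$ is totally disconnected. Its annihilator $M_j$ therefore satisfies $V'=\bigcup_n\frac1{n!}M_j$. Each quotient $\frac1{n!}M_j/M_j$ is finite, because $M_j$ is torsion free of finite rank. Thus $X_{W'}$ is an inverse limit of finite-to-one extensions of $X_{W'}/H_j$. Such extensions and limits preserve zero entropy, so $h_\nu(g)=0$.

Integrating, we see that $g$ has zero entropy for the marginal of $\sigma$ on $X_{W'}$. Only this fact and $T(\Q)$-invariance are used below. We replace $W$ by $W'$ and $\sigma$ by this marginal, and we must find lifts with $a_p=0$.

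\emph{Step 3: approximate lifts.} Fix a basis of $W$, and use sup norms and the associated operator norms. For an adelic vector or a rational matrix $a$, put $H(a)=\prod_q\max(1,\norm{a}_q)$. Call $x\in X$ \emph{$n$-good} if it has a lift $a$ with
\[H(a)\leq p^{n/10}\quad\text{and}\quad\norm{a}_p\leq p^{-n/2}.\]
If $a$ and $a'$ witness this for $n$ and $n+1$, then $a-a'\in W$ and
\[\prod_q\norm{a-a'}_q\leq2p^{-n/2}H(a)H(a')<1\]
for large $n$. The product formula forces $a=a'$. So a point which is $n$-good for all large $n$ has a lift with $a_p=0$.

As $W$ is discrete in $W_\A$, there is a compact neighbourhood $C$ of $0$ with $(C-gC)\cap W=\{0\}$. Suppose that $g^jz=\pi(b^{(j)})$ with $b^{(j)}\in C$ for all $|j|\leq n$. Then $b^{(j+1)}=gb^{(j)}$ for $-n\leq j<n$, so $b=b^{(0)}$ satisfies $g^jb\in C$ for $|j|\leq n$. The matrix $g$ is diagonalisable over $\Q_p$, and \eqref{hyp} gives
\begin{equation}\label{bowen}
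H(b)\leq C_1,\qquad\norm{b}_p\leq C_1p^{-n},
\end{equation}
with $C_1$ independent of $z$ and $n$.

\emph{Step 4: counting collisions.} The entries of $Q(t,t')$ are fixed rational functions. So there is $C_2$ such that $H(Q(t,t'))\leq N^{C_2}$ for large $N$ and all integers $t,t'\in(N,2N]$ at which the matrix exists. Take $N=\lfloor p^{n/(20C_2)}\rfloor$.

Choose a finite Borel partition $\mathcal P$ of $X$ such that $P-P\subset\pi(C)$ for every $P\in\mathcal P$. Call $x$ \emph{$n$-typical} if its atoms in $\bigvee_{j=0}^ng^{-j}\mathcal P$ and $\bigvee_{j=0}^ng^j\mathcal P$ both have measure at least $N^{-1/4}$. By zero entropy and the Shannon--McMillan--Breiman theorem, almost every point is $n$-typical for all large $n$. The $n$-typical points occupy at most $N^{1/2}$ atoms of $\mathcal P_n=\bigvee_{|j|\leq n}g^j\mathcal P$.

Let $Z_n$ be the set of points which are $n$-typical but not $n$-good. Suppose that $y=u(t)x$ and $y'=u(t')x$ lie in the same atom of $\mathcal P_n$, where $t,t'\in(N,2N]$ and $Q(t,t')$ exists. Then $y-y'$ has a lift $b$ satisfying \eqref{bowen}. The vector $a=Q(t,t')b$ is a lift of $y$ with
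\[H(a)\leq C_1p^{n/20},\qquad\norm{a}_p\leq C_1p^{-19n/20}.\]
So $y$ is $n$-good once $n$ is large. Consequently, for every $x$, at most $DN^{1/2}$ integers $t\in(N,2N]$ have $u(t)x\in Z_n$. By invariance,
\[\sigma(Z_n)=\frac1N\int\sum_{N<t\leq2N}1_{Z_n}(u(t)x)\,d\sigma(x)\leq DN^{-1/2}.\]
This is summable in $n$. By the Borel--Cantelli lemma, almost every point is $n$-good for all large $n$, and Step 3 finishes the proof.
\end{proof}

\section{\textbf{The unipotent dichotomy}}
\begin{proof}[Proof of Proposition \ref{unip}]
If $\psi_1,\ldots,\psi_s$ are characters of $\Q$, not all trivial, then $\prod_j\psi_j(t^j)$ has mean zero along every F\o lner sequence in $\Q$. This follows from van der Corput's lemma by induction on the largest $j$ with $\psi_j\neq1$. Indeed, for $j\geq2$, differencing by $h\neq0$ leaves the leading term $\psi_j(jht^{j-1})$, and $t\mapsto\psi_j(jht)$ is non-trivial.

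Fix $x$ and put $x_j=N^jx/j!$. Then
\[(\exp(tN)x)(v)=x(v)\prod_{j\geq1}x_j(t^jv).\]
The vectors $v$ such that every $x_j$ with $j\geq1$ is trivial on $\Q v$ form a subspace $U(x)^\perp$. By the first paragraph, the orbit of $x$ equidistributes for $\delta_x*m_{U(x)}$. Invariance gives
\[\sigma=\int\delta_x*m_{U(x)}\,d\sigma(x).\]
Almost all of these components are thin, so $U(x)=0$ almost surely. This means that $Nx=0$.
\end{proof}

\section{\textbf{Existence of invariant measures}}
For a finite set $\Sigma\ni\infty$ of places, write $G_\Sigma=\prod_{p\in\Sigma}G(\Q_p)$, and let $\Z_\Sigma$ be the ring of $\Sigma$-integers. The real case of the next lemma is contained in \cite{Moz}. We include a proof in the Appendix.

\begin{lem}\label{mozes}
Let $H$ be a linear algebraic $\Q$-group, let $\Lambda\subset H_\Sigma$ be a discrete subgroup, and let $\varphi:\SL_2\to H$ be a homomorphism defined over $\Q_q$, where $q\in\Sigma$. A probability measure on $H_\Sigma/\Lambda$ which is invariant under the image of the upper triangular group is invariant under $\varphi(\SL_2(\Q_q))$.
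\end{lem}

\begin{proof}[Proof of Theorem \ref{F} via Lemma \ref{mozes}]
Let $\mathcal K$ be the given set. Write $G=RL$, where $R$ is the solvable radical and $L$ is a semisimple $\Q$-subgroup. The map $R\rtimes L\to G$ is a central isogeny, so commutators lift over $\Q$, and $R(\Q)L(\Q)$ contains $[\Gamma,\Gamma]$. The fixed points in $\mathcal K$ of the amenable normal subgroup $R(\Q)$ form a non-empty compact convex $\Gamma$-invariant set. If $L(\Q)$ has a fixed point there, then the Markov--Kakutani theorem for the remaining abelian quotient finishes the proof. So we may assume that $G$ is semisimple.

Fix a basis of $V$ and a matrix realisation of $G$. For all large $\Sigma$, the group $\Gamma_\Sigma=G(\Z_\Sigma)$ preserves $V(\Z_\Sigma)$. It therefore acts on the dual group $X_\Sigma=W_\Sigma/W(\Z_\Sigma)$, which is a factor of $X$. Let $\mathcal K_\Sigma$ be the image of $\mathcal K$ on this factor. It suffices to find a $\Gamma_\Sigma$-fixed point in each $\mathcal K_\Sigma$. Indeed, the preimages in $\mathcal K$ of the fixed point sets are compact and decrease with $\Sigma$, and their intersection consists of $\Gamma$-invariant measures.

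The group $\Gamma_\Sigma$ is a lattice in $G_\Sigma$ \cite[Chapter 5]{PR}. Consider the bundle
\[Y=(G_\Sigma\ltimes W_\Sigma)/(\Gamma_\Sigma\ltimes W(\Z_\Sigma))\longrightarrow G_\Sigma/\Gamma_\Sigma,\]
with compact fibre $X_\Sigma$. Let $\widetilde{\mathcal K}$ consist of the probability measures on $Y$ which project to Haar measure and whose conditional measure over almost every $g\Gamma_\Sigma$ is $g_*\nu_g$ with $\nu_g\in\mathcal K_\Sigma$. This set is convex and $G_\Sigma$-invariant, and a fundamental domain shows that it is non-empty. It is tight. It is also closed, since $\mathcal K_\Sigma$ is cut out by countably many continuous linear inequalities. So it is compact.

For $q\in\Sigma$ let $P_q\subset G(\Q_q)$ be a minimal parabolic subgroup. The group $\prod_qP_q$ is amenable, so it fixes some $\lambda\in\widetilde{\mathcal K}$. For each simple relative root $\beta$ at $q$, the Jacobson--Morozov theorem gives an $\mathfrak{sl}_2$-triple with components in $\mathfrak g_\beta$, $\mathfrak g_0$ and $\mathfrak g_{-\beta}$. The associated upper triangular group lies in $P_q$. By Lemma \ref{mozes}, $\lambda$ is invariant under a non-trivial element of the root group of $-\beta$.

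Every subgroup of $G(\Q_q)$ containing $P_q$ is a standard parabolic subgroup \cite[\S21]{Bor}, and only $G(\Q_q)$ contains such an element for every $\beta$. Hence $\lambda$ is $G_\Sigma$-invariant, so $\nu_g$ is almost everywhere constant. As $\nu_{g\gamma}=\gamma^{-1}_*\nu_g$ for $\gamma\in\Gamma_\Sigma$, this constant is the required fixed point.
\end{proof}

\section{\textbf{Appendix}}
\begin{proof}[Proof of Lemma \ref{mozes}]
We use the measure classification theorem of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}. It states that a probability measure on $H_\Sigma/\Lambda$ which is invariant and ergodic under a unipotent one-parameter subgroup of $H(\Q_q)$ is carried by a single closed orbit of its stabiliser.

We may assume that $\varphi$ is non-trivial. Let $U$ and $U^-$ be the images of the upper and lower unipotent groups, and let $a=\varphi(\mathrm{diag}(t,t^{-1}))$ with $|t|_q>1$. Let $\lambda=\int\lambda_y\,d\lambda(y)$ be the $U$-ergodic decomposition of the given measure, and let $M_y\supset U$ be the stabiliser of $\lambda_y$. This closed subgroup is locally a product of real and $p$-adic Lie groups \cite[\S1]{Ra}, with Lie algebra $\mathfrak m_y=\bigoplus_{p\in\Sigma}\mathfrak m_{y,p}$.

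For almost every $y$, the measure $\lambda_y$ on $M_yy$ determines a Haar measure on $M_y$, and hence one on $\mathfrak m_y$. Fix a Euclidean norm on the real Lie algebra of $H$ and sup norms at the finite places. Let $c(y)\in(0,\infty)$ be the mass of the product of the unit balls in $\mathfrak m_y$. Let $\omega_y$ generate the top exterior power of $\mathfrak m_{y,q}$.

Since $a$ normalises $U$ and preserves $\lambda$, we have $\lambda_{ay}=a_*\lambda_y$. Conjugation by $a$ is trivial at the places other than $q$, so a change of variables gives
\[\frac{\norm{a^n\omega_y}}{\norm{\omega_y}}=\frac{c(y)}{c(a^ny)}\quad\text{for all }n\in\Z.\]
By Poincar\'e recurrence, the right side is almost surely bounded along some sequence tending to $+\infty$ and along one tending to $-\infty$. Hence $\omega_y$ has weight zero. It is also fixed by $U$, which is unipotent and normalises $\mathfrak m_{y,q}$. A highest weight vector of weight zero is fixed by $\SL_2$.

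So $\mathfrak m_{y,q}$ is normalised by $\varphi(\SL_2)$. It contains the Lie algebra of $U$, and therefore also that of $U^-$. Thus $M_y$ contains $U$ and a neighbourhood of the identity in $U^-$, which together generate $\varphi(\SL_2(\Q_q))$. Almost every $\lambda_y$ is invariant under this group, and so is $\lambda$.
\end{proof}

\end{document}
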